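# Non-uniqueness of entropy solutions with a single smooth shock for the compressible Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that entropy solutions of the two-dimensional compressible Euler equations are not unique in the class of piecewise smooth functions, and hence not in $BV\cap L^\infty$. For every law $p=\rho^\gamma$ with $\gamma\ge1$, we find bounded data, away from vacuum and smooth except at one point, that have a continuum of solutions. Each solution has exactly one discontinuity, a convex Lax shock that is uniformly stable in Majda's sense. The same holds for the full Euler system of an ideal gas with $\gamma$ close to 1. The proof uses no convex integration, forcing or computer assistance.

## 1. Introduction

We consider
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p=0,\qquad x\in\mathbb R^2. \tag{1}$$
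In the *isentropic system*, $p=\rho^\gamma$. In the *full system*, $p$ is an unknown and
$$\partial_t\big(p+\tfrac{\gamma-1}2\rho|u|^2\big)+\operatorname{div}\big((\gamma p+\tfrac{\gamma-1}2\rho|u|^2)u\big)=0. \tag{2}$$
An *entropy solution* is a bounded weak solution satisfying the local energy inequality (isentropic system) or the local entropy inequality (full system).

### Previous results

Lipschitz solutions are unique among entropy solutions [8]. Majda [16] proved local well-posedness in the piecewise smooth class for compatible data with a smooth, uniformly stable shock front.

In $L^\infty$, uniqueness fails by the work of De Lellis and Székelyhidi [9]. It fails for planar Riemann data with shocks [6, 18], also for the full system [1], and for contact discontinuities [13, 15]. The best Hölder regularity known to me for non-unique entropy solutions is $C^{1/7-}$, obtained in three dimensions by Giri and Kwon [11]. Mao and Qu [17] reach $C^{1/3-}$, without the entropy inequality.

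All these results use convex integration, and none produces two solutions of bounded variation. They leave open whether the entropy condition gives uniqueness among the flows of classical gas dynamics, which are smooth apart from finitely many fronts. Elling [10] gave numerical evidence in 2006 that it does not, using data with vortex sheets. To my knowledge no example has been proved for these gases, either in the piecewise smooth class or in $BV$.

### The result

**Theorem 1.** *Let $k\ge2$. Consider either*

*(a) the isentropic system with any $\gamma\ge1$, or*

*(b) the full system with $1<\gamma<\gamma_0$, for a suitable $\gamma_0=\gamma_0(k)>1$.*

*There are initial data, homogeneous of degree zero and $C^\infty$ on $\mathbb R^2\setminus\{0\}$, and entropy solutions $\mathcal U_A$, $A\in[-1,1]$, on $[0,1]\times\mathbb R^2$ with these data, such that:*

1. *Density and pressure are bounded below by a positive constant.*
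2. *$\mathcal U_A$ has exactly one surface of discontinuity. Its section at time $t>0$ is a closed strictly convex curve of diameter comparable to $t$. For $t>0$ the surface is $C^k$, and $\mathcal U_A$ is $C^k$ up to it from both sides. Off the surface, $|\nabla_{t,x}\mathcal U_A|\le C/(t+|x|)$.*
3. *The discontinuity is everywhere a Lax shock satisfying Majda's uniform stability condition.*
4. *$\mathcal U_0$ is self-similar. If $A\ne A'$, then $\mathcal U_A$ and $\mathcal U_{A'}$ differ on every time interval $(0,T)$.*

**Corollary.** *In cases (a) and (b), entropy solutions are not unique in $L^\infty_t(BV\cap L^\infty)(\mathbb T^d)$, for any $d\ge2$.*

I do not treat the full system for general $\gamma$, or Elling's particular data.

### The idea

The construction has a parallel in the paper of Coulombel and Williams [7] on the Majda–Rosales theory of Mach stems. They show that a real root of the Lopatinskii determinant, that is, a free wave running along the front with speed $V$, becomes a steady mode in the right frame. An exact front with a shallow angle then bifurcates from it, once the upstream state is treated as an unknown.

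Our gases have no such root. However, in the isentropic case the equation for $V$ in [7, §2] tends to $(V^2-1)^2=0$ as the compression ratio tends to infinity, with downstream density and pressure equal to 1. So an infinitely strong shock carries free waves, like a taut string.

We close this string into a loop and give it a shallow corrugation. We make it exactly steady in self-similar variables by solving for the upstream flow. A corrugation *without mirror symmetry* turns one neutral wave into a growing one (§2). For a strong but finite shock, this yields a mode $t^\lambda$ with $\operatorname{Re}\lambda$ as large as we wish (§§3–4). The mode vanishes at $t=0$ and generates new solutions (§5).

Deducing non-uniqueness from an unstable self-similar solution is the strategy of Jia–Šverák [14] and Vishik [21]; see also [2]. The high-order approximation in §5 follows Grenier [12]. Our background flow is a non-circular analogue of Noh's accretion shock. The classical Noh solution was found to be linearly stable in [20].

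**Notation.** $\Omega=-\Omega$ is a smooth domain close to the unit disc $\mathbb D$. Its boundary $\Gamma$ has the counterclockwise arclength parametrization $Y(s)$, tangent $e$, outer normal $n$ and curvature $\kappa$. Put $h=Y\cdot n$ and $b=Y\cdot e$. Then
$$n_s=\kappa e,\qquad e_s=-\kappa n,\qquad h_s=\kappa b.$$
From §3 on, all scalar fields are even and all vector fields are odd under $y\mapsto-y$.

## 2. A non-real eigenvalue

The following problem will be the adjoint of the linearized shock problem at infinite strength.

**Proposition 2.** *Let $\gamma\ge1$. There are domains $\Omega=-\Omega$, arbitrarily $C^\infty$-close to $\mathbb D$, for which*
$$\Delta F+EF=0\ \text{ in }\Omega,\qquad F_{ss}+\kappa\,\partial_nF+\gamma EF=0\ \text{ on }\Gamma \tag{3}$$
*has an even solution $0\ne F\in C^2(\overline\Omega)$ with $E\notin\mathbb R$.*

**Proof.** Let $\zeta$ be the complex coordinate and $\partial=\partial_\zeta$.

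*Step 1: the disc.* Put
$$\varphi_l(x)=\sum_{j\ge0}\frac{|l|!\,(-Ex/4)^j}{j!\,(j+|l|)!},\qquad F_l=\zeta^l\varphi_l(|\zeta|^2),$$
with $\bar\zeta^{|l|}$ in place of $\zeta^l$ if $l<0$. Each $F_l$ solves the Helmholtz equation in the plane. On the unit circle, the boundary operator in (3) maps $F_l$ to $\sigma_l(E)e^{il\theta}$, where
$$\sigma_l(E)=(|l|-l^2+\gamma E)\varphi_l(1)+2\varphi_l'(1).$$

Write $\varphi=\varphi_2$. Then $\varphi(x)=\prod_i(1-Ex/j_i^2)$, where the $j_i$ are the positive zeros of the Bessel function $J_2$. Comparing linear terms gives $\sum j_i^{-2}=1/12$. We have $\sigma_2=\varphi(1)D(E)$ with
$$D(E)=\gamma E-2-\sum_i\frac{2E}{j_i^2-E}.$$
For $0\le E\le3$ we have $j_i^2-E\ge\frac34j_i^2$. Hence $\varphi(1)>0$ and $D'\ge\gamma-\frac8{27}$ on this interval, while $D(0)=-2$ and $D(3)\ge3\gamma-\frac83>0$. So there is $E_0\in(0,3)$ with
$$\sigma_2(E_0)=0,\qquad \sigma_2'(E_0)>0.$$
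Also $\sigma_l(E_0)=-l^2(1+o(1))$ as $|l|\to\infty$.

*Step 2: the domains, and an identity.* Let $N$ be a large even integer and $\alpha$ a small real number. For $|w|\le1$ set
$$g=\alpha(w^N+iw^{2N}),\qquad G=\alpha(w^N+2iw^{2N}),\qquad Z=w(1+g/N).$$
Then $Z'=1+G+g/N$. For fixed $N$ and small $\alpha$, the map $Z$ is conformal, and $\Omega=Z(\mathbb D)$ satisfies $\Omega=-\Omega$.

On $\Gamma$ we have $e=iwZ'/|Z'|$ and
$$F_{ss}+\kappa\partial_nF=D^2F(e,e)=e^2\partial^2F+\bar e^2\bar\partial^2F+\tfrac12\Delta F.$$
For a Helmholtz solution, the boundary expression in (3) multiplied by $|Z'|^2$ is therefore
$$\mathcal R[F]=-w^2Z'^2\,\partial^2F-\bar w^2\bar Z'^2\,\bar\partial^2F+(\gamma-\tfrac12)E|Z'|^2F .$$
Here and below, $F$ and its derivatives are evaluated at $Z(w)$.

Let $\langle\cdot\rangle$ denote the mean over $|w|=1$. Apply the Cauchy–Pompeiu formula
$$\langle f\rangle=f(0)+\frac1\pi\int_{\mathbb D}w^{-1}\partial_{\bar w}f\,dA$$
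to $Z'^2\partial^2F$, and its conjugate version to $\bar w^4\bar Z'^2\bar\partial^2F$. Since $4\partial\bar\partial F=-EF$, we obtain
$$\langle\bar w^2\mathcal R[F]\rangle=E\,\mathcal I[F]-\partial^2F(0), \tag{4}$$
where
$$\mathcal I[F]=(\gamma-\tfrac12)\langle\bar w^2|Z'|^2F\rangle+\frac1{4\pi}\int_{\mathbb D}|Z'|^2\big(w^{-1}Z'\partial F+\bar w^3\bar Z'\bar\partial F\big)\,dA .$$

*Step 3: a solution modulo $\alpha^4$.* Write $f=\mathcal O(c_N)$ if the Taylor coefficients of $f$ at $\alpha=0$ of order at most 3 are $O(c_N)$ as $N\to\infty$. For example, $(1+g/N)^l=\mathcal O(1)$ if $|l|\le7N$. Hence, for $l=2+qN$ with $0<|q|\le6$,
$$(\nabla^jF_l)\circ Z=\mathcal O\big(N^j|w|^{N-2-j}\big),\qquad j=0,1,2. \tag{5}$$
The same bounds hold for derivatives in $E$ near $E_0$.

We seek
$$E=\sum_{j=0}^3E_j\alpha^j,\qquad F=F_2+F^\sharp,\qquad F^\sharp=\sum_{j=1}^3\sum_{0<|q|\le2j}c_{qj}\,\alpha^jF_{2+qN},$$
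such that $\mathcal R[F]=O(\alpha^4)$. The coefficient of $\alpha^j$ in $\mathcal R[F]$ contains only the frequencies $2+qN$ with $|q|\le2j$. It equals
$$E_j\sigma_2'(E_0)w^2+\sum_{q\neq 0}c_{qj}\,\sigma_{2+qN}(E_0)\,w^{2+qN}$$
plus terms determined at lower orders. So we can solve successively for $j=1,2,3$. By (5) and induction the lower-order terms are $O(1)$, and thus
$$E_j=O(1),\qquad c_{qj}=O(N^{-2}).$$

By (5) and $\int_{\mathbb D}|w|^{N-4}dA=O(1/N)$, we have $\mathcal I[F^\sharp]=\mathcal O(N^{-2})$. Also $\partial^2F(0)=2$. Thus (4) gives
$$\Phi(E(\alpha),\alpha)=\mathcal O(N^{-2}),\qquad\text{where }\ \Phi(E,\alpha):=E\,\mathcal I[F_2]-2. \tag{6}$$
Note that $\Phi(E,0)=\sigma_2(E)$.

*Step 4: the imaginary part.* We compute $\operatorname{Im}\mathcal I[F_2]$ for real $E$. On $|w|=1$,
$$\operatorname{Im}(\bar w^2F_2)=\frac{2\varphi(1)}N\operatorname{Im}g+\mathcal O(N^{-2}),\qquad \langle|1+G|^2\operatorname{Im}g\rangle=\operatorname{Im}\langle gG\bar G\rangle=-2\alpha^3 .$$
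So the boundary term contributes $-(4\gamma-2)\varphi(1)\alpha^3/N+\mathcal O(N^{-2})$.

In the area term, dropping every occurrence of $g/N$ changes the integrand by $\mathcal O(|w|^N/N)$, and hence the integral by $\mathcal O(N^{-2})$. The imaginary part of the remaining integrand is
$$|1+G|^2\operatorname{Im}G\cdot\big(2\varphi(x)+(x-x^3)\varphi'(x)\big),\qquad x=|w|^2.$$
Replacing the last factor by $2\varphi(1)$ costs $\mathcal O(N^{-2})$, because $\int_{\mathbb D}(1-|w|)|w|^NdA=O(N^{-2})$. The angular mean of $|1+G|^2\operatorname{Im}G$ is $-2\alpha^3|w|^{4N}$. So the area term contributes $-\varphi(1)\alpha^3/(2N)+\mathcal O(N^{-2})$. Altogether,
$$\operatorname{Im}\Phi(E,\alpha)=-(4\gamma-\tfrac32)\,E\varphi(1)\,\frac{\alpha^3}N+\mathcal O(N^{-2}).$$
The same error bounds hold after differentiation in $E$.

Thus the Taylor coefficients of $\Phi$ at $(E_0,0)$ are $O(1)$, and those of degree at most 2 in $\alpha$ are real up to $O(N^{-2})$. Taking imaginary parts in (6), order by order, gives $\operatorname{Im}E_1=O(N^{-2})$, $\operatorname{Im}E_2=O(N^{-2})$ and
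$$\operatorname{Im}E_3=\frac{(4\gamma-\frac32)E_0}{N\,D'(E_0)}+O(N^{-2}).$$
Fix $N$ so large that $\operatorname{Im}E_3\ne0$ and $\sigma_{2+qN}(E_0)\neq0$ for all $q\ne0$.

*Step 5: an exact solution.* Pull (3) back by $Z$ and add the normalization $\partial^2F(0)=2$. Work with functions in $C^{2,1/2}(\overline{\mathbb D})$ satisfying $F(e^{2\pi i/N}w)=e^{4\pi i/N}F(w)$. These functions are even.

At $\alpha=0$, the derivative with respect to $(F,E)$ is Fredholm of index zero, since $F\mapsto(\Delta F,(\partial_s^2-1)F|_\Gamma)$ is an isomorphism. Let $(\dot F,\dot E)$ lie in its kernel. Then $\dot F-\dot E\,\partial_EF_2$ is a Helmholtz solution, and by the normalization it has no frequency 2. The boundary condition at frequency 2 gives $\dot E\sigma_2'(E_0)=0$. The other frequencies then give $\dot F=0$.

The implicit function theorem yields an exact solution $(F,E)$ within $O(\alpha^4)$ of the one in Step 3. Hence $\operatorname{Im}E\ne0$ for all small $\alpha\ne0$. ∎

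## 3. The self-similar solution

Until §6 we treat the isentropic system. Let $\varepsilon>0$ be small and put $y=x/(\varepsilon t)$. For $y\in\Omega$ take the constant state $(\rho,u,p)=(1,0,1)$. The shock is $\{y\in\Gamma\}$, and the superscript $+$ denotes the outer, upstream state. Bounds $O(\varepsilon^j)$ on $\Gamma$ hold in every $C^m(\Gamma)$.

For a front with outer normal $\nu$ and normal speed $\sigma$, the Rankine–Hugoniot conditions with nonzero mass flux $j$ are
$$\rho(\sigma-u\cdot\nu)=j:=\rho^+(\sigma-u^+\cdot\nu),\qquad (u-u^+)\cdot\nu^\perp=0,\qquad p-p^+=j\,(u-u^+)\cdot\nu. \tag{7}$$
For our front, $\nu=n$ and $\sigma=\varepsilon h$. Conditions (7) hold with
$$\rho^+=r,\qquad u^+=-an,\qquad \frac{r(1-r^\gamma)}{1-r}=\varepsilon^2h^2,\qquad a=\frac{1-r^\gamma}{\varepsilon h}, \tag{8}$$
where $r=\varepsilon^2(h^2+O(\varepsilon^2))$. This is a compressive Lax shock.

Majda's uniform stability condition reads $\mathrm{Ma}^2(\rho/\rho^+-1)<1$ for the isentropic system, where $\mathrm{Ma}$ is the normal Mach number behind the shock. For the full system the right side is $1/\gamma$. See [16], [4, Ch. 15] and [7, §2]. Here
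$$\mathrm{Ma}^2(1/r-1)=(1-p^+)/\gamma, \tag{9}$$
so the shock is uniformly stable.

**Lemma 3.** *There is $\eta=\eta(\gamma)>0$ with the following property. Suppose $\|\kappa-1\|_{C^3}+\|h-1\|_{C^3}\le\eta$ and $\varepsilon$ is small. Then (8) extends to a solution $\mathcal U^+$ of (1) that is homogeneous of degree zero in $(t,x)$. It is defined outside and slightly inside the shock, is smooth up to $t=0$ for $x\ne0$, and has density bounded below. On $\Gamma$, with derivatives taken in $y$,*
$$\partial_nu^+=O(\varepsilon),\qquad \partial_n\log\rho^+=-\kappa+O(\varepsilon^2). \tag{10}$$

**Proof.** Let $c$ be the sound speed, and put
$$v=\varepsilon u,\qquad Q=\varepsilon\int_1^\rho\frac{c(\varrho)}{\varrho}\,d\varrho,\qquad \chi=\varepsilon c=\varepsilon\sqrt\gamma+\tfrac{\gamma-1}2Q,\qquad W=v-\varepsilon^2y.$$
The self-similar equations are
$$W\cdot\nabla Q+\chi\operatorname{div}v=0,\qquad W\cdot\nabla v+\chi\nabla Q=0.$$

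Use coordinates $y=Y(s)+d\,n(s)$ and write $v=v_1n+v_2e$. Set $H=1+\kappa d$, $\omega=\varepsilon^2(h+d)-v_1$ and $W_2=v_2-\varepsilon^2b$. The equations become
$$\begin{aligned}
\omega\,\partial_dQ-\chi\,\partial_dv_1&=H^{-1}\big[W_2\partial_sQ+\chi(\partial_sv_2+\kappa v_1)\big],\\
\omega\,\partial_dv_1-\chi\,\partial_dQ&=H^{-1}W_2(\partial_sv_1-\kappa v_2),\\
\omega\,\partial_dv_2&=H^{-1}\big[W_2(\partial_sv_2+\kappa v_1)+\chi\,\partial_sQ\big].
\end{aligned}$$
This system is symmetric hyperbolic, with $d$ as time, as long as $\omega>|\chi|$.

*An a priori bound.* Put
$$X=(Q,\ v_1+1/h,\ v_2),\qquad \omega_0=\frac1h+\varepsilon^2(h+d),\qquad m(d)=\frac1{(1+d)(1+\varepsilon^2d)}.$$
Then $1/(\omega_0H)\le Cm$, $\ \varepsilon^2/\omega_0^2\le Cm$, and $\int_0^\infty m\le3\log(1/\varepsilon)$. Dividing the system by $\omega$ gives
$$A_0\partial_dX=A_1\partial_sX-BX+R,\qquad B=\frac{\kappa}{h\omega_0H}\operatorname{diag}\big(\tfrac{\gamma-1}2,0,1\big)\ge0,$$
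with
$$A_0=I-\frac\chi\omega S_{12},\qquad A_1=\frac{W_2I+\chi S_{13}}{\omega H}.$$
Here $S_{ij}$ has entries 1 in positions $(i,j)$ and $(j,i)$ and is zero elsewhere. The remainder $R$ contains no derivatives of $X$. It consists of terms with a factor $\varepsilon$, terms at least quadratic in $X$, and the term $-v_2\,\partial_s(1/h)/(\omega H)$.

Let $\mathcal E^2=\sum_{j\le2}\int_\Gamma A_0\partial_s^jX\cdot\partial_s^jX\,ds$. Suppose $\mathcal E\le\eta$ and $\varepsilon\le\eta$. With $C$ depending only on $\gamma$,
$$\|R\|_{H^2}\le Cm(\varepsilon+\eta\mathcal E),\qquad \|\partial_sB\|_{C^1}\le C\eta m,\qquad \|A_0-I\|_{H^2}\le C\eta,$$
$$\|A_1\|_{H^2}+\|\partial_dX\|_{H^1}+\|\partial_dA_0\|_{L^\infty}\le Cm(\varepsilon+\mathcal E).$$
Since $B\ge0$, the $H^2$ energy estimate gives $\mathcal E'\le Cm(\varepsilon+\eta\mathcal E)$. By (8), $\mathcal E(0)\le C\varepsilon\log(1/\varepsilon)$. Gronwall's inequality yields
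$$\mathcal E(d)\le C\varepsilon^{1-3C\eta}\log(1/\varepsilon)\le\varepsilon^{1/2}$$
if first $\eta$ and then $\varepsilon$ are small. This closes the bootstrap, so the solution exists for all $d\ge0$. Local existence extends it to small negative $d$.

*Behaviour at $t=0$.* Fix $\varepsilon$ and put $\vartheta=1/(1+d)$. Since $\vartheta^2\omega H$ is smooth and positive up to $\vartheta=0$, the system is symmetric hyperbolic in $(\vartheta,s)$ with smooth coefficients for $0\le\vartheta\le1$. The $H^2$ bound therefore continues the solution smoothly to $\vartheta=0$.

For $\gamma>1$, the equation $W\cdot\nabla\chi+\frac{\gamma-1}2\chi\operatorname{div}v=0$ is a linear transport equation with bounded coefficients in these variables. Hence $\chi>0$ on $[0,1]\times\Gamma$. For $\gamma=1$ we have $\rho=e^{Q/\varepsilon}>0$.

Write $x/\varepsilon=tY(s)+d'n(s)$ with $d'=td$. Then $s$ and $\vartheta=t/(t+d')$ are smooth functions of $(t,x)$ up to $t=0$, $x\neq0$. This proves the asserted regularity.

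*Proof of (10).* With $q=\log\rho$, the equations read
$$W\cdot\nabla q+\operatorname{div}v=0,\qquad W\cdot\nabla v+\chi^2\nabla q=0.$$
On $\Gamma$, both $v$ and $W$ equal $-n/h+O(\varepsilon^2)$, while $\chi^2=O(\varepsilon^2)$ and $\partial_sq=O(1)$. Solving for the normal derivatives gives $\partial_nv=O(\varepsilon^2)$ and $\partial_nq=-\kappa+O(\varepsilon^2)$. ∎

We now have a self-similar entropy solution $\mathcal U_0$. The data in Theorem 1 are $\mathcal U^+(0,\cdot)$.

## 4. Linear instability

### The linearized problem

We leave $\mathcal U^+$ unchanged. We perturb the inner state and the front:
$$(p,u)=(1,0)+t^\mu\,(P,U)(y),\qquad y=Y(s)+t^\mu\delta(s)\,n(s).$$
Put $z=\varepsilon\mu$ and $D_z=z-\varepsilon\,y\cdot\nabla$. On $\Gamma$, write $U=U_nn+U_ee$.

The first variations of the normal, the normal speed and the mass flux are
$$\dot\nu=-\delta_se,\qquad \dot\sigma=(z+\varepsilon)\delta-\varepsilon b\delta_s,\qquad \dot j=\varepsilon h\,\delta\,\partial_n\log\rho^++r(\dot\sigma-\delta\,n\cdot\partial_nu^+).$$
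Linearizing (7) gives
$$\begin{aligned}
U_n&=\dot\sigma+\varepsilon hP/\gamma-\dot j,\\
U_e&=-a\delta_s+\delta\,e\cdot\partial_nu^+,\\
P&=a\dot j+\gamma r^\gamma\delta\,\partial_n\log\rho^++\varepsilon h(U_n-\delta\,n\cdot\partial_nu^+).
\end{aligned}$$
For small $\varepsilon$ these equations can be solved as $(P,U)=\mathcal B\delta=(\mathcal B_P\delta,\mathcal B_U\delta)$. Here $\mathcal B$ is a first-order differential operator in $s$, affine in $z$, whose leading coefficient does not depend on $z$. By (8) and (10),
$$P=-\kappa\delta+O(\varepsilon),\qquad U_n=z\delta+O(\varepsilon),\qquad \varepsilon hU_e=-\delta_s+O(\varepsilon). \tag{11}$$
Each $O(\varepsilon)$ stands for a combination of $\delta$ and $\delta_s$ with coefficients $O(\varepsilon)$, locally uniformly in $z$.

With source terms, the linearized problem is
$$D_zU+\nabla P=\mathbf f,\quad D_zP+\gamma\operatorname{div}U=f\ \text{ in }\Omega,\qquad (P,U)=\mathcal B\delta+\mathbf g\ \text{ on }\Gamma. \tag{12}$$

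We eliminate $U$. Suppose the first equation in (12) holds, and put $R=D_zP+\gamma\operatorname{div}U-f$. Since $\operatorname{div}D_z=D_{z-\varepsilon}\operatorname{div}$,
$$D_{z-\varepsilon}R=D_{z-\varepsilon}D_zP-\gamma\Delta P+\gamma\operatorname{div}\mathbf f-D_{z-\varepsilon}f. \tag{13}$$
On $\Gamma$ the first equation says $\varepsilon h\,\partial_nU=zU-\varepsilon b\,\partial_sU+\nabla P-\mathbf f$. Insert this in $\operatorname{div}U=n\cdot\partial_nU+e\cdot\partial_sU$ and use $h_s=\kappa b$. This gives
$$\frac{\varepsilon h}\gamma R=\Lambda(P,U)-\mathbf f\cdot n-\frac{\varepsilon h}\gamma f\quad\text{on }\Gamma, \tag{14}$$
where
$$\Lambda(P,U)=\partial_nP+\frac{\varepsilon h}\gamma D_zP+(z+\varepsilon h\kappa-\varepsilon b\,\partial_s)U_n+\partial_s(\varepsilon hU_e).$$

Define
$$T_\varepsilon(z)(P,\delta)=\big(\gamma\Delta P-D_{z-\varepsilon}D_zP,\ \ P|_\Gamma-\mathcal B_P\delta,\ \ \Lambda(P,\mathcal B_U\delta)\big)$$
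as an operator between the spaces of even functions
$$\mathcal X=C^{2,\frac12}(\overline\Omega)\times C^{3,\frac12}(\Gamma),\qquad \mathcal Y=C^{\frac12}(\overline\Omega)\times C^{2,\frac12}(\Gamma)\times C^{1,\frac12}(\Gamma).$$
It is polynomial in $z$, and $T_\varepsilon(z)-T_\varepsilon(z')$ is compact. By (11), as $\varepsilon\to0$ it converges in operator norm, locally uniformly in $z$, to
$$T_0(z)(P,\delta)=\big(\gamma\Delta P-z^2P,\ \ P+\kappa\delta,\ \ \partial_nP+z^2\delta-\delta_{ss}\big).$$
The terms $z^2\delta-\delta_{ss}$ are the string described in the introduction.

**Lemma 4.** *The domain $\Omega$ can be chosen to satisfy the hypothesis of Lemma 3 and the following. For small $\varepsilon$, $T_\varepsilon(z)$ is Fredholm of index zero for all $z$ and invertible at $z=1$. Moreover, it is not invertible at some $z_\varepsilon$ with $\operatorname{Re}z_\varepsilon\ge c_0$, where $c_0>0$ is independent of $\varepsilon$.*

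**Proof.** Up to compact terms, $T_0(z)$ is the isomorphism $(P,\delta)\mapsto(\gamma\Delta P,\,P|_\Gamma,\,\partial_nP+\delta-\delta_{ss})$. So it has index zero.

On the disc, a kernel element of $T_0(1)$ with frequency $l$ requires $\Lambda_l=1+l^2$, where $\Lambda_l$ is the Dirichlet-to-Neumann eigenvalue of $\Delta-1/\gamma$. The Dirichlet principle, with the harmonic extension of $e^{il\theta}$ as competitor, gives $\Lambda_l\le|l|+\frac12<1+l^2$. So $T_0(1)$ is invertible on the disc, and hence on all nearby domains.

Fix such a domain from Proposition 2, close enough to the disc for Lemma 3. For small $\varepsilon$, $T_\varepsilon(1)$ is invertible, so every $T_\varepsilon(z)$ is Fredholm of index zero.

Since $E\notin\mathbb R$, there is $z_0$ with $z_0^2=-\gamma E$ and $\operatorname{Re}z_0>0$. If $T_0(z_0)(P,\delta)=(f_1,f_2,f_3)$, then Green's formula and (3) give
$$\frac1\gamma\int_\Omega Ff_1+\int_\Gamma f_2\,\partial_nF-\int_\Gamma Ff_3=\int_\Gamma\delta\,\big(F_{ss}+\kappa\partial_nF-z_0^2F\big)=0.$$
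So $T_0(z_0)$ is not surjective.

By the analytic Fredholm theorem, $T_0$ is invertible on a small circle about $z_0$ in the right half-plane. On that circle, $T_\varepsilon^{-1}$ is bounded uniformly for small $\varepsilon$. Suppose $T_\varepsilon$ were invertible throughout the enclosed disc for a sequence $\varepsilon\to0$. The maximum principle would then bound $T_\varepsilon(z_0)^{-1}$ uniformly. This would make $T_0(z_0)$ invertible, a contradiction. ∎

Put $K=k+10$ and $M=K+\frac32$. **From now on $\varepsilon$ is fixed**, so small that $\operatorname{Re}z_\varepsilon/\varepsilon>M$.

### Regularity

The velocity perturbation has finite regularity at $y=0$. We need a class in which this regularity does not deteriorate under iteration.

For non-integer $m>0$, let $\mathcal A^m$ consist of the functions that are smooth on $\overline\Omega\setminus\{0\}$ and equal a polynomial plus a remainder $g$ satisfying
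$$|\nabla^jg|\le C_j|y|^{m-j}\quad\text{for all }j\ge0.$$
This is an algebra contained in the Hölder space $C^m$. For $m>1$, differentiation maps it to $\mathcal A^{m-1}$, and Leibniz' rule gives
$$u\in\mathcal A^m,\quad u(0)=0,\quad f\in\mathcal A^{m-1}\quad\Longrightarrow\quad uf\in\mathcal A^m. \tag{15}$$
Let $\mathcal S$ be the space of triples $(P,U,\delta)$ with
$$P\in\mathcal A^{M+1},\qquad U\in\mathcal A^M,\qquad \operatorname{div}U\in\mathcal A^M,\qquad \delta\in C^\infty(\Gamma).$$

**Lemma 5.** *Let $z=\varepsilon\mu$ with $\operatorname{Re}\mu>M$. If $T_\varepsilon(z)$ is invertible, then (12) has a unique solution in $\mathcal S$ for all $\mathbf f,f\in\mathcal A^M$ and all smooth $\mathbf g$. Otherwise, the homogeneous problem has a nonzero solution in $\mathcal S$.*

**Proof.** Require that the right sides of (13) and (14) vanish, with the boundary values of $(P,U)$ prescribed by (12). This is an equation $T_\varepsilon(z)(P,\delta)=(f_1,f_2,f_3)$, with $f_1\in\mathcal A^{M-1}$ and $f_2,f_3$ smooth. Solve it in the invertible case, and take a nonzero kernel element otherwise.

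The Fredholm property gives the estimate $\|\cdot\|_{\mathcal X}\le C(\|T_\varepsilon(z)\,\cdot\|_{\mathcal Y}+\|\cdot\|_{C^0})$. Applying it repeatedly to tangential difference quotients, and recovering normal derivatives from the equation, shows that $\delta$ is smooth and that $P$ is smooth near $\Gamma$.

The interior operator is elliptic, so $P$ is smooth away from 0 and lies in $C^{M+1}$. Subtract its Taylor polynomial at 0 of degree $\lfloor M\rfloor+1$. The remainder is $O(|y|^{M+1})$, and its image under the elliptic operator has $j$-th derivatives $O(|y|^{M-1-j})$. Rescaled Schauder estimates on dyadic annuli give $P\in\mathcal A^{M+1}$.

Next solve $(\mu-y\cdot\nabla)U=\mathbf k:=(\mathbf f-\nabla P)/\varepsilon$ with the prescribed boundary values:
$$U(\varrho Y)=\varrho^\mu U(Y)+\varrho^\mu\int_\varrho^1\xi^{-\mu-1}\,\mathbf k(\xi Y)\,d\xi,\qquad 0<\varrho\le1.$$
Here $\mathbf k\in\mathcal A^M$. Its polynomial part, taken of degree less than $M$, contributes a polynomial plus a function homogeneous of degree $\mu$. Since $\operatorname{Re}\mu>M$, all contributions other than that polynomial are $O(\varrho^M)$, together with all their $\varrho\partial_\varrho$ and $\partial_s$ derivatives. So $U\in\mathcal A^M$.

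By (13) and (14), $D_{z-\varepsilon}R=0$ and $R|_\Gamma=0$. Hence $R=0$. This proves (12), and also $\gamma\operatorname{div}U=f-D_zP\in\mathcal A^M$. Uniqueness in the invertible case follows from the same reduction. ∎

## 5. The nonlinear solutions

Let $\tau=\log t$. To fix the front, use the map
$$\Psi(\tau,y)=y+\delta(\tau,s(y))\,\tilde n(y),$$
where $\tilde n$ is a smooth odd extension of $n$ supported near $\Gamma$. The unknown is $X=(\mathbf w,\delta)$, where $\mathbf w=(p-1,u)\circ\Psi$. Equations (1) and (7), with $\mathcal U^+$ evaluated at $Y+\delta n$, take the form
$$L[X]\mathbf w=0\ \text{ in }\Omega,\qquad \mathcal H(X)=0\ \text{ on }\Gamma. \tag{16}$$
Here $L[X]=\partial_\tau+\sum_jA_j(y,\mathbf w,\delta,\nabla_{\tau,s}\delta)\,\partial_j$, and $\mathcal H$ is a smooth function of $(s,\mathbf w,\delta,\nabla_{\tau,s}\delta)$.

The solution $X=0$ is $\mathcal U_0$. The linearization of (16) at 0, acting on $e^{\mu\tau}(P,U,\delta)$, is equivalent to (12). Write
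$$d\mathcal H(0)X=\mathcal H_0X+\mathbf c(s)\,\delta,$$
where $\mathcal H_0$ contains the terms in $\mathbf w$ and $\nabla_{\tau,s}\delta$.

### Majda's estimate

Let $I=(-\infty,\tau_0]$. On $I\times\Omega$ put
$$\|V\|_{m,\beta}=\sum_{j\le m}\beta^{m-j}\|e^{-\beta\tau}\nabla_{\tau,y}^jV\|_{L^2},$$
and let $|\cdot|_{m,\beta}$ be the corresponding norm on $I\times\Gamma$. Set
$$\mathcal N_m(V,\psi)=\beta^{1/2}\|V\|_{m,\beta}+|V|_{m,\beta}+|\psi|_{m+1,\beta}.$$
We use the linear theory of uniformly stable shocks in the following form (Majda [16]; see also Métivier [19] and [4, Ch. 12]).

**Linear theorem.** *There are $\eta_0,\beta_0,C>0$, independent of $\tau_0$, with the following property. Suppose $\mathbf w$, its trace, $\delta$ and $\nabla\delta$ have $H^K$ norms at most $\eta_0$ over $I$. Let $\beta\ge\beta_0$ and $\|\mathbf f\|_{K,\beta}+|\mathbf g|_{K,\beta}<\infty$. Then the problem*
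$$L[X]V=\mathbf f,\qquad \mathcal H_0(V,\psi)=\mathbf g$$
*has a unique solution with $\mathcal N_K(V,\psi)<\infty$, and*
$$\mathcal N_m(V,\psi)\le C\big(\beta^{-1/2}\|\mathbf f\|_{m,\beta}+|\mathbf g|_{m,\beta}\big),\qquad m=0,K. \tag{17}$$

That theory requires a symmetrizable system with characteristics of constant multiplicity, a noncharacteristic front, and the uniform Lopatinskii condition. The first two hold for a Lax shock of the Euler equations. At $X=0$, the frozen problem at a point of $\Gamma$ is the planar shock problem in moving coordinates. There are no stable modes ahead of the shock, so the Lopatinskii condition involves only the inner side [7, §2]. It holds by (9), and it persists under small changes of the coefficients. By uniqueness, solutions inherit our parity convention.

We have $|\mathbf c\psi|_{m,\beta}\le C\beta^{-1}|\psi|_{m+1,\beta}$. Increase $\beta_0$ so that a boundary term $\mathbf c\psi$ contributes at most $\frac14\mathcal N_m(V,\psi)$ to the right side of (17).

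### Choice of the mode

Let
$$\Sigma=\{\mu:\ \operatorname{Re}\mu>M,\ \ T_\varepsilon(\varepsilon\mu)\text{ is not invertible}\}.$$
This set is nonempty by Lemma 4. If $\mu\in\Sigma$ had $\operatorname{Re}\mu>\beta_0$, then (17) with $\beta=\beta_0$ would force the mode $e^{\mu\tau}(P,U,\delta)$ of Lemma 5 to vanish. So $\operatorname{Re}\mu$ is bounded on $\Sigma$.

Choose $\lambda\in\Sigma$ with
$$2\operatorname{Re}\lambda>\sup_{\mu\in\Sigma}\operatorname{Re}\mu. \tag{18}$$
Let $0\ne X_{10}\in\mathcal S$ be a corresponding mode, chosen real if $\lambda$ is real. Put $X_{01}=\overline{X_{10}}$.

### Approximate solutions

For $|A|\le1$ and an integer $J$, we seek
$$X^{\rm a}=(\mathbf w^{\rm a},\delta^{\rm a})=\sum_{1\le i+j\le J}A^{i+j}e^{(i\lambda+j\bar\lambda)\tau}X_{ij},\qquad X_{ij}\in\mathcal S,$$
where $i,j\ge0$ are integers. Expand (16) in powers of $Ae^{\lambda\tau}$ and $Ae^{\bar\lambda\tau}$, treated as independent variables. For $i+j\ge2$, the coefficient $X_{ij}$ must solve (12) with $\mu=i\lambda+j\bar\lambda$ and with sources determined by lower orders. By (18), $T_\varepsilon(\varepsilon\mu)$ is invertible.

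We check that the sources lie in $\mathcal A^M$. They are smooth away from $y=0$. Near 0 the map $\Psi$ is the identity, and with $\mathcal D=\varepsilon(\partial_\tau-y\cdot\nabla)$ the equations are
$$\begin{aligned}
\mathcal Du+\nabla p&=-u\cdot\nabla u-(\rho^{-1}-1)\nabla p,\\
\mathcal Dp+\gamma\operatorname{div}u&=-u\cdot\nabla p-\gamma(p-1)\operatorname{div}u.
\end{aligned} \tag{19}$$
By induction, the lower-order coefficients of $p$, $\nabla p$, $u$ and $\operatorname{div}u$ lie in $\mathcal A^M$. Those of $u$ are odd and so vanish at 0. Hence (15) handles $u\cdot\nabla u$, and the algebra property handles the other terms.

Lemma 5 therefore gives every $X_{ij}$. By uniqueness $X_{ji}=\overline{X_{ij}}$, so $X^{\rm a}$ is real. Since $M>K+1$, Taylor's formula gives
$$L[X^{\rm a}]\mathbf w^{\rm a},\ \ \mathcal H(X^{\rm a})=O\big(e^{(J+1)\tau\operatorname{Re}\lambda}\big)\quad\text{as }\tau\to-\infty, \tag{20}$$
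together with their derivatives of order at most $K$.

### Exact solutions

Fix $\beta>\max(\beta_0,\operatorname{Re}\lambda)$, and then $J$ with $(J+1)\operatorname{Re}\lambda>\beta$. Below, $o(1)$ refers to $\tau_0\to-\infty$ and is uniform for $|A|\le1$.

Given $\Xi=(V,\psi)$ with $\mathcal N_K(\Xi)\le1$, define $\widetilde\Xi=(\widetilde V,\widetilde\psi)$ by
$$L[X^{\rm a}+\Xi]\,\widetilde V=-L[X^{\rm a}+\Xi]\,\mathbf w^{\rm a},\qquad \mathcal H_0\widetilde\Xi=\mathcal H_0\Xi-\mathcal H(X^{\rm a}+\Xi).$$
The unweighted norms of $X^{\rm a}$ and $\Xi$ are $o(1)$, so the linear theorem applies.

By (20), the residuals of $X^{\rm a}$ have weighted norms $o(1)$. The rest of the interior source is $(L[X^{\rm a}]-L[X^{\rm a}+\Xi])\mathbf w^{\rm a}$. It has norm $o(1)\mathcal N_K(\Xi)$, since $H^K$ is an algebra and $\nabla\mathbf w^{\rm a}=o(1)$ in $H^K$. The rest of the boundary source is
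$$-\mathbf c\psi-\int_0^1\big[d\mathcal H(X^{\rm a}+\theta\Xi)-d\mathcal H(0)\big]\Xi\,d\theta,$$
and the coefficients in brackets are $o(1)$ in $H^K(I\times\Gamma)$. Thus (17) gives
$$\mathcal N_K(\widetilde\Xi)\le\big(\tfrac14+o(1)\big)\mathcal N_K(\Xi)+o(1).$$

For two inputs $\Xi_1,\Xi_2$ we have
$$L[X^{\rm a}+\Xi_1](\widetilde V_1-\widetilde V_2)=\big(L[X^{\rm a}+\Xi_2]-L[X^{\rm a}+\Xi_1]\big)(\mathbf w^{\rm a}+\widetilde V_2),$$
and $\nabla(\mathbf w^{\rm a}+\widetilde V_2)=o(1)$ in $L^\infty$. The boundary terms are treated as before. So (17) with $m=0$ gives
$$\mathcal N_0(\widetilde\Xi_1-\widetilde\Xi_2)\le\big(\tfrac14+o(1)\big)\mathcal N_0(\Xi_1-\Xi_2).$$

The ball $\{\mathcal N_K\le1\}$ is complete for the norm $\mathcal N_0$. For $\tau_0$ sufficiently negative, the map therefore has a fixed point $\Xi$. Then $X_A=X^{\rm a}+\Xi$ solves (16) on $I$. By Sobolev embedding it is small in $C^k$, and
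$$X_A=2A\operatorname{Re}\big(e^{\lambda\tau}X_{10}\big)+o\big(e^{\tau\operatorname{Re}\lambda}\big)\quad\text{as }\tau\to-\infty, \tag{21}$$
uniformly in space. For $A=0$ the fixed point is $0$.

## 6. Proofs of the main results

### Theorem 1(a)

For $0<t\le e^{\tau_0}$, define $\mathcal U_A$ by $X_A$ inside the curve $x=\varepsilon t\,\Psi(\log t,\Gamma)$, and by $\mathcal U^+$ outside it. Since $X_A$ is small in $C^k$, properties 1 and 2 follow from Lemma 3.

The jump satisfies (7) and is close to that of $\mathcal U_0$. So it is a compressive, uniformly stable Lax shock, and such a shock satisfies the entropy condition.

For $|x|>Ct$, every $\mathcal U_A$ equals $\mathcal U^+$. Write the weak formulation and the entropy condition on $\{t>t_1\}$, and let $t_1\to0$. By bounded convergence, $\mathcal U_A$ is an entropy solution with data $\mathcal U^+(0,\cdot)$.

The solution $\mathcal U_A$ determines its front, and hence determines $X_A$. So (21) gives property 4. Finally, a dilation of $(t,x)$ preserves the data and turns the time interval into $[0,1]$. ∎

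### Theorem 1(b)

Fix $\Omega$ and $\varepsilon$ as above for $\gamma=1$. Use the unknowns $(p,u,S)$ with $S=p\rho^{-\gamma}$. For smooth flows, (1)–(2) is a symmetrizable hyperbolic system depending smoothly on $\gamma\ge1$. At $\gamma=1$, isothermal flows are its solutions with $S\equiv1$, and the extra jump condition says that $S$ is continuous.

*The background.* With inner state $(\rho,u,p)=(1,0,1)$ and $\sigma=\varepsilon h$, the jump conditions give
$$\rho^+=\frac{(\gamma+1)\sigma^2}{(\gamma-1)\sigma^2+2\gamma},\qquad p^+=\frac{2\sigma^2-(\gamma-1)}{\gamma+1},\qquad u^+=\sigma\Big(1-\frac1{\rho^+}\Big)n.$$
As $\gamma\to1$, these data converge smoothly to the isothermal data (8). In the variables $(\vartheta,s)$ of Lemma 3, the outer problem is a symmetrizable hyperbolic Cauchy problem on a compact cylinder. By continuous dependence, it has a smooth solution close to the isothermal one when $\gamma$ is close to 1. Identity (9) still holds, and $p^+>0$, so the shock is uniformly stable.

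*The linear problem.* The interior equations for $(P,U)$ are still those of (12). The linearized jump conditions express $(P,U,\dot S)$ on $\Gamma$ in terms of $\delta$. The coefficients of the resulting operator $\mathcal B$ converge smoothly to the isothermal ones as $\gamma\to1$. So $T_\varepsilon(z)$ converges in norm to the isothermal operator, locally uniformly in $z$. The perturbation argument of Lemma 4 shows that, for $\gamma$ close to 1, it is Fredholm of index zero and is not invertible at some $z$ with $\operatorname{Re}z>\varepsilon M$.

*The nonlinear problem.* Equations (19) hold with $\rho^{-1}=(S/p)^{1/\gamma}$, together with $\mathcal DS=-u\cdot\nabla S$. We take the coefficients of $S$ in $\mathcal A^M$. Their sources lie in $\mathcal A^M$ by (15), and they are found by the transport formula in Lemma 5. The rest of §5 and the proof of (a) apply unchanged. ∎

### The corollary

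Modify the data smoothly in $|x|\ge3$ so that they are constant for $|x|\ge4$, keeping density and pressure positive. Take a classical solution whose smooth initial data agree with the modified data in $|x|\ge1$. By finite propagation speed, it agrees for a short time with every $\mathcal U_A$ near $|x|=2$.

Glue the solutions there, periodize, rescale, and add $d-2$ dummy variables. The resulting solutions lie in $L^\infty_tBV_x$, because $1/|x|$ is locally integrable in the plane and the shock has length $O(t)$. ∎

Both parts of Theorem 1 show that the Lax inequalities and uniform stability do not select a unique solution. Whether vanishing viscosity does so for these data is open. For selection results of that kind, see [3] in one dimension and [5] for small planar shocks in two.

## References

1. H. Al Baba, C. Klingenberg, O. Kreml, V. Mácha, S. Markfelder, *Non-uniqueness of admissible weak solution to the Riemann problem for the full Euler system in 2D*, arXiv:1805.11354.
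2. D. Albritton, E. Brué, M. Colombo, *Non-uniqueness of Leray solutions of the forced Navier–Stokes equations*, Ann. of Math. 196 (2022).
3. S. Bianchini, A. Bressan, *Vanishing viscosity solutions of nonlinear hyperbolic systems*, Ann. of Math. 161 (2005).
4. S. Benzoni-Gavage, D. Serre, *Multi-dimensional Hyperbolic Partial Differential Equations*, Oxford University Press, 2007.
5. G. Chen, J. Cheng, A. Vasseur, Y. Wang, *Uniqueness and stability of planar shock wave to 2D compressible Euler equations in the vanishing viscosity limit of compressible Navier–Stokes equations*, arXiv:2610.10341.
6. E. Chiodaroli, C. De Lellis, O. Kreml, *Global ill-posedness of the isentropic system of gas dynamics*, Comm. Pure Appl. Math. 68 (2015).
7. J.-F. Coulombel, M. Williams, *On the Mach stem configuration with shallow angle*, arXiv preprint, July 2018.
8. C. Dafermos, *Hyperbolic Conservation Laws in Continuum Physics*, 4th ed., Springer, 2016.
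9. C. De Lellis, L. Székelyhidi, *On admissibility criteria for weak solutions of the Euler equations*, Arch. Ration. Mech. Anal. 195 (2010).
10. V. Elling, *A possible counterexample to well posedness of entropy solutions and to Godunov scheme convergence*, Math. Comp. 75 (2006).
11. V. Giri, H. Kwon, *On non-uniqueness of continuous entropy solutions to the isentropic compressible Euler equations*, arXiv:2109.12165.
12. E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000).
13. K. Horimoto, *Non-uniqueness of admissible weak solutions to the two-dimensional barotropic compressible Euler system with contact discontinuities*, arXiv:2603.23921.
14. H. Jia, V. Šverák, *Are the incompressible 3d Navier–Stokes equations locally ill-posed in the natural energy space?*, J. Funct. Anal. 268 (2015).
15. S. Krupa, L. Székelyhidi, *Contact discontinuities for 2-D isentropic Euler are unique in 1-D but wildly non-unique otherwise*, Comm. Math. Phys. (2025).
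16. A. Majda, *The stability of multi-dimensional shock fronts* and *The existence of multi-dimensional shock fronts*, Mem. Amer. Math. Soc. 275 and 281 (1983).
17. S. Mao, P. Qu, *An Onsager-type theorem for the compressible Euler equations*, arXiv:2610.41499.
18. S. Markfelder, C. Klingenberg, *The Riemann problem for the multidimensional isentropic system of gas dynamics is ill-posed if it contains a shock*, Arch. Ration. Mech. Anal. 227 (2018).
19. G. Métivier, *Stability of multidimensional shocks*, in *Advances in the Theory of Shock Waves*, Birkhäuser, 2001.
20. A. L. Velikovich et al., *Stability of stagnation via an expanding accretion shock wave*, arXiv:1603.05149.
21. M. Vishik, *Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid*, Parts I and II, arXiv preprints, 2018.
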